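\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathsf D}
\newcommand{\LL}{\mathcal L}
\newcommand{\dr}{\mathbf d}
\newcommand{\ip}[1]{\mathbf i_{#1}}
\newcommand{\KO}{KO^{-1}}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\MSO}{MSO}
\DeclareMathOperator{\ph}{ph}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Existence of closed Dirac structures}
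\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Lagrangian subbundle of $TM\oplus T^*M$ has a class in $\KO(M)$. We prove
that, on a compact manifold of any dimension, the subbundle is homotopic to a
closed (integrable) Dirac structure whenever this class is divisible by two. The
same holds for every twisting three-form. Thus the existence $h$-principle for
Dirac structures holds on a subgroup of finite index in the group of homotopy
classes, and Bott's vanishing theorem has no analogue for their characteristic
classes. An invariant version produces Dirac structures to which optimal
reduction applies. The case of classes that are not divisible by two is left open.
\end{abstract}

\noindent\textbf{AMS Classification:} Primary subjects: 53D17, 57R42.
Secondary subjects: 53D20, 55R12, 19L64.

\noindent\textbf{Keywords:} Dirac structures, $h$-principle, immersions, real
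$K$-theory, optimal reduction.

\tableofcontents

\section{Introduction}

A Dirac structure on a manifold $M$ is a Lagrangian subbundle of $TM\oplus T^*M$
(\cite{CW88}, \cite{Co90}). Two-forms, bivector fields and tangent distributions
are examples. The structure is called closed if its sections are closed under
the Courant bracket, and most of the theory rests on this condition. In
particular, the optimal momentum maps of \cite{JR10} are leaf space projections,
and that paper points out that without closedness the distributions defining
them are in general not integrable. One would therefore like to know how
restrictive closedness is. Which Dirac structures can be deformed into closed ones?

For distributions this question is classical. \cite{Bo70} found obstructions in
rational cohomology, and \cite{Th74} reduced the existence of foliations of
codimension at least two to homotopy theory. For contact structures on compact
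manifolds there is no obstruction (\cite{BEM15}). On open manifolds there are
existence theorems for regular Poisson structures (\cite{FF12}) and, very
recently, for complex structures (\cite{QT26}).

For Dirac structures the formal side of the problem is well understood. A
Riemannian metric identifies them with orthogonal automorphisms of $TM$
(\cite{Co90}), so their homotopy classes form a group $\LL(M)$, which maps to
$\KO(M)$. The resulting characteristic classes are discussed in \cite{KSS05} and,
in degrees one and three, in \cite{AM12}. The usual closed examples, however,
reach very little of this group. Poisson structures represent the unit, while
presymplectic forms and foliations give elements of order at most two. Elements
of infinite order come from special constructions, such as the twisted
Cartan--Dirac structure on a compact Lie group (\cite{SW01}). We know of no
general existence theorem in the literature.

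We prove the following (Theorem \ref{main}).
\begin{quote}
\emph{Let $M$ be a compact manifold and $H$ a closed three-form on $M$. Every
Dirac structure whose class in $\KO(M)$ is divisible by two is homotopic to a
Dirac structure that is closed for the $H$-twisted Courant bracket.}
\end{quote}
There is no condition on the dimension, the fundamental group or the
orientability of $M$. The homotopy classes in question form a normal subgroup of
$\LL(M)$ with quotient $(\Z/2)^r$. So every square and every commutator is
represented by a closed Dirac structure, and the rational characteristic classes
of closed Dirac structures contain a full lattice in $\bigoplus_kH^{4k-1}(M;\Q)$.
For instance, every sphere $S^{4k-1}$ carries infinitely many pairwise
non-homotopic closed Dirac structures. The theorem is not the full
$h$-principle. It says nothing about the remaining cosets, for which we have
neither a general construction nor an obstruction.

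The proof has three steps. First, we attach a closed Dirac structure to each
self-transverse immersion of codimension three with oriented normal bundle. It is
obtained by placing in every normal disc one rotation invariant model whose
leaves are spheres. Where several sheets meet, the models occupy independent
directions, so their product is still closed. Second, a form of the splitting
theorem of \cite{Se73} and \cite{Be74} shows that these structures realize all of
$2\KO(M)$. Third, the kernel of $\LL(M)\to\KO(M)$ is generated by explicit closed
Dirac structures supported near points and circles, and these can be kept away
from the immersion.

\paragraph{Outline of the paper.}
Section \ref{sec:prelim} collects the facts on Dirac structures and on stable
homotopy theory that are used later. Section \ref{sec:embedded} introduces the
local model and explains the construction for an embedded submanifold, where no
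gluing is needed. Immersions are treated in Section \ref{sec:immersion}, and the
classes they realize are determined in Section \ref{sec:stable}. Section
\ref{sec:unstable} deals with the kernel of stabilization. The existence theorem
and its consequences are in Section \ref{sec:main}. Section \ref{sec:reduction}
gives the invariant version and its relation to optimal reduction, and Section
\ref{sec:examples} contains examples. An appendix constructs the compatible
coordinates needed along an immersion.

\paragraph{Notations and conventions.}
Manifolds are smooth and have no boundary. Except in Section \ref{sec:reduction}
and in local statements, $M$ is compact and connected of dimension $n$. As in
\cite{JR10}, a Dirac structure is not assumed to be closed. A \emph{homotopy} of
Dirac structures is a smooth path of Lagrangian subbundles. We write $W^\circ$
for the annihilator of $W\subseteq TM$, and $r_v$ for the reflection in the
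hyperplane orthogonal to a unit vector $v$. For a finite complex $X$, the group
$\KO(X)$ is the set of free homotopy classes of maps from $X$ to
$\OO=\bigcup_k\OO(k)$. It is a finitely generated Abelian group.

\section{Dirac structures, orthogonal automorphisms, and stable maps}
\label{sec:prelim}

\subsection{The Courant tensor}

The bundle $TM\oplus T^*M$ carries the pairing
$\langle(X,\alpha),(Y,\beta)\rangle=\alpha(Y)+\beta(X)$ and the bracket
\[
[(X,\alpha),(Y,\beta)]=([X,Y],\pounds_X\beta-\ip{Y}\dr\alpha).
\]
For a Dirac structure $\D$, the formula
$\Upsilon_\D(d_1,d_2,d_3)=\langle[d_1,d_2],d_3\rangle$ defines a section of
$\Lambda^3\D^*$, and $\D$ is closed if and only if $\Upsilon_\D=0$. Let
$\pi_{TM}:\D\to TM$ be the projection and $\mathsf{G_1}=\pi_{TM}(\D)$. If $\D$ is
closed, then $\mathsf{G_1}$ integrates to a generalized foliation by presymplectic
leaves, and these leaves with their two-forms determine $\D$ (\cite{Co90}).
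Products of closed Dirac structures are closed.

If $H$ is a closed three-form, we call $\D$ \emph{$H$-closed} when
$\Upsilon_\D+\pi_{TM}^*H=0$. For a two-form $B$, put
$e^B(X,\alpha)=(X,\alpha+\ip{X}B)$. Then (\cite{SW01})
\begin{equation}\label{gauge}
\D\text{ is $H$-closed}\quad\Longrightarrow\quad
e^B\D\text{ is $(H-\dr B)$-closed},
\end{equation}
and $t\mapsto e^{tB}\D$ is a homotopy from $\D$ to $e^B\D$.

The \emph{support} of $\D$ is the closure of the set of points $m$ where
$\D(m)\neq\{0\}\oplus T_m^*M$.

\subsection{The group of homotopy classes}

Choose a Riemannian metric on $M$. By \cite{Co90}, the formula
\[
\D_A=\bigl\{\bigl(v-Av,\,(v+Av)^\flat\bigr)\mid v\in TM\bigr\}
\]
is a bijection between sections $A$ of the bundle of groups $\OO(TM)$ and Dirac
structures. The identity corresponds to $\{0\}\oplus T^*M$, and $\mathsf{G_1}$ is
the image of $1-A$. We say that $\D_A$ is of \emph{even type} if $\det A=1$, that
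is, if the fibers of $\mathsf{G_1}$ have even dimension. If
$A(m)=A_V\oplus1_{V^\perp}$ for a subspace $V\subseteq T_mM$, then
\begin{equation}\label{subspace}
\D_A(m)=\{(v,\alpha)\mid v\in V,\ (v,\alpha|_V)\in\D_{A_V}\}.
\end{equation}
The right hand side involves the metric only through its restriction to $V$.

The homotopy classes of Dirac structures thus form the group
$\LL(M)=\pi_0\Gamma(\OO(TM))$. Since metrics form a convex set, the group
structure does not depend on the metric. Two Dirac structures with disjoint
supports can be glued to a single one. It represents the product of their
classes, and it is closed if both of them are.

An orthogonal automorphism $A$ of a Euclidean vector bundle $V\to X$ has a class
$[V,A]\in\KO(X)$, obtained by embedding $V$ in a trivial bundle and extending $A$
by the identity. This class is additive under direct sums and under composition.
Hence
\[
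\kappa:\LL(M)\to\KO(M),\qquad \kappa(\D_A):=[TM,A],
\]
is a homomorphism. The Pontryagin character, that is, the Chern character of the
complexification, gives an isomorphism
$\KO(M)\otimes\Q\cong\bigoplus_kH^{4k-1}(M;\Q)$. We write $\ph(\D)$ for the
Pontryagin character of $\kappa(\D)$.

\begin{lemma}\label{stablerange}
If $V\to M$ is a Euclidean vector bundle of rank at least $n+2$, then the
homomorphism $\pi_0\Gamma(\OO(V))\to\KO(M)$ is injective.
\end{lemma}

\begin{proof}
Suppose that $[V,A]=0$. Then $A\oplus1$ is homotopic to the identity on
$V\oplus V'$ for some bundle $V'$. After adding a complement of $V'$, we may take
$V'=\R^j$. Evaluation on the last basis vector is a fibration from
$\Gamma(\OO(V\oplus\R^i))$ to the space of sections of the sphere bundle
$S(V\oplus\R^i)$, with fiber $\Gamma(\OO(V\oplus\R^{i-1}))$. For $i\geq1$ the
spheres have dimension greater than $n+1$, so the base of this fibration is
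simply connected. Hence each stabilization is injective on $\pi_0$.
\end{proof}

\subsection{Stable maps and direct sums}\label{subsec:stable}

Direct sum makes $\OO$ an infinite loop space (\cite{BV68}), and this is the
infinite loop structure that we use. Consequently, a stable map $\phi:X_+\to Y$
and a pointed map $\sigma:Y\to\OO$ determine a class $\phi^*\sigma\in\KO(X)$,
functorially in $\phi$. We need two standard results, which describe this class
as a direct sum.

\medskip
\noindent\textbf{(S1)} (\cite{KP72}; see also \cite{Ad78}, Chapter 4.)
\emph{For a finite covering $p:\tilde X\to X$ of finite complexes there is a
stable map $t:X_+\to\tilde X_+$ such that $t^*[V,A]=[p_*V,p_*A]$. Here $p_*$ is
the direct sum over the fibers of $p$.}
\medskip

Let $\MSO(3)$ be the Thom space of the tautological bundle over the Grassmannian
of oriented three-planes $V\subseteq\R^\infty$. Let $a:D^3\to\SO(3)$ be a
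continuous map, equal to $1$ on the boundary and satisfying $a(gx)=ga(x)g^{-1}$
for $g\in\SO(3)$. Then $a$ makes sense on the unit ball of any oriented Euclidean
three-space, and it defines a pointed map
\[
\sigma_a:\MSO(3)\to\OO,\qquad(V,x)\mapsto a(x)\oplus1_{V^\perp}.
\]
Call $f:N\to M$ \emph{admissible} if $N$ is compact and $f$ is a self-transverse
immersion of codimension three with oriented normal bundle $\nu$. A \emph{tube}
for $f$ is an immersion $e:D(\nu)\to M$ of the unit disc bundle of a metric on
$\nu$, which extends $f$ and induces a positive multiple of the identity on $\nu$.

\medskip
\noindent\textbf{(S2)} (\cite{KS78}, Theorem 1.1; see also \cite{RS03}.)
\emph{An admissible immersion $f$ determines a stable map
$\phi_f:M_+\to\MSO(3)$, and every stable homotopy class of such maps arises in
this way. In the model of $\Omega^\infty\Sigma^\infty\MSO(3)$ by labelled
configurations, $\phi_f$ sends $m$ to the finite set $e^{-1}(m)$, labelled by the
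classifying map $D(\nu)\to\MSO(3)$.}
\medskip

The structure map of the infinite loop space $\OO$ sends a labelled configuration
to the direct sum of its labels. So $\phi_f^*\sigma_a$ has the following
description. Let $V\to M$ be a Euclidean bundle. Let $j_u:\nu_q\to V_{e(u)}$, for
$u\in D(\nu_q)$, be a continuous family of isometric embeddings whose images are
orthogonal for distinct points $u$ in one fiber of $e$. Then
\begin{equation}\label{directsum}
\phi_f^*\sigma_a=[V,A],\qquad
A(m)=\Bigl(\bigoplus_{u\in e^{-1}(m)}j_u\,a(u)\,j_u^{-1}\Bigr)\oplus1 .
\end{equation}
Any such family can be used, because two of them, with values in $V$ and $V'$,
are joined in $V\oplus V'$ by the families $\cos t\,j+\sin t\,j'$.

Finally, we recall a standard consequence of duality.

\begin{lemma}\label{degreeone}
Let $c:Y\to X$ be a map of degree $\pm1$ between compact connected parallelizable
manifolds of the same dimension $d$. Then there is a stable map
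$\tau:X_+\to Y_+$ such that $c\circ\tau$ is stably homotopic to the identity.
\end{lemma}

\begin{proof}
By \cite{At61}, the Spanier--Whitehead duals of $X_+$ and $Y_+$ are
$\Sigma^{-d}X_+$ and $\Sigma^{-d}Y_+$. The dual of $c$ thus gives a stable map
$\tau':X_+\to Y_+$, which induces on homology the Poincar\'e dual of $c^*$. Hence
$c\circ\tau'$ induces $\pm1$ on integral homology and is a stable equivalence.
Put $\tau=\tau'\circ(c\circ\tau')^{-1}$.
\end{proof}

\section{The embedded case}\label{sec:embedded}

All our local models are closed for the same elementary reason.

\begin{lemma}\label{ranktwo}
Let $W$ be an involutive subbundle of rank two of the tangent bundle of a
Riemannian manifold, and let $A$ be an orthogonal automorphism which is the
identity on $W^\perp$. Then $\D_A$ is closed.
\end{lemma}

\begin{proof}
We have $\mathsf{G_1}\subseteq W$ and $\{0\}\oplus W^\circ\subseteq\D_A$. If
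$(X,\alpha)\in\Gamma(\D_A)$ and $\beta\in\Gamma(W^\circ)$, then
$[(X,\alpha),(0,\beta)]=(0,\pounds_X\beta)$, and $\pounds_X\beta$ annihilates $W$
by involutivity. So the alternating three-form $\Upsilon_{\D_A}$ descends to
$\D_A/(\{0\}\oplus W^\circ)$. This bundle has rank two, and therefore
$\Upsilon_{\D_A}=0$.
\end{proof}

Fix a smooth nondecreasing function $\vartheta:[0,\infty)\to[0,2\pi]$, equal to
$0$ on $[0,\frac13]$ and to $2\pi$ on $[\frac23,\infty)$.

\begin{definition}\label{model}
For $x\in\R^3$, let $a(x)$ be the rotation by the angle $\vartheta(|x|)$ about the
axis oriented by $x$, with $a(0)=1$. The \emph{sphere model} of size
$\varepsilon>0$ is the Dirac structure $\mathsf S_\varepsilon$ on Euclidean $\R^3$
defined by the automorphism $x\mapsto a(x/\varepsilon)$. We write
$\sigma=\sigma_a$.
\end{definition}

The sphere model is $\SO(3)$-invariant and supported in
$\{\varepsilon/3\leq|x|\leq2\varepsilon/3\}$. It is closed by Lemma \ref{ranktwo},
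applied to the tangent planes of the spheres about the origin. Its leaves are the
spheres on which $0<\vartheta<2\pi$, together with single points. On a sphere the
presymplectic form is $\pm\cot(\vartheta/2)$ times the area form, so it passes
through zero where $\vartheta=\pi$. The model is a compactly supported, untwisted
version of the Cartan--Dirac structure of $\operatorname{SU}(2)$.

Now let $N\subseteq M$ be a compact submanifold of codimension three with oriented
normal bundle. A tubular neighborhood of $N$ has charts
$(x,y)\in\R^3\times\R^{n-3}$ related by $x'=g(y)x$ and $y'=\psi(y)$, with
$g(y)\in\SO(3)$. In each chart, take the product of $\mathsf S_\varepsilon$ with
the zero Poisson structure in the variables $y$. The changes of charts preserve
the leaves and their two-forms. So these products define a closed Dirac structure,
which extends to $M$ by $\{0\}\oplus T^*M$. Its class in $\KO(M)$ is the pullback
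of $\sigma$ by the Pontryagin--Thom map $M\to\MSO(3)$.

In this way one obtains the pullbacks of $\sigma$ by maps of spaces. By (S2),
allowing $N$ to be immersed will give its pullbacks by all stable maps.

\section{The Dirac structure of an immersion}\label{sec:immersion}

Let $f:N\to M$ be admissible. For $q\in f^{-1}(m)$, the \emph{branch} $q$ is the
germ at $m$ of the image of a small neighborhood of $q$.

\begin{definition}\label{charts}
A \emph{product chart} at $m$ is a germ at $m$ of a coordinate system
$\bigl((x_q)_{q\in f^{-1}(m)},y\bigr)$, with $x_q\in\R^3$, such that each branch
$q$ is the set $\{x_q=0\}$ and its normal bundle is oriented by $x_q$. Two product
charts at $m$ are \emph{equivalent} if they are related by
\begin{equation}\label{transition}
x_q'=g_q(y)\,x_q,\qquad y'=\psi(y),\qquad g_q(y)\in\SO(3).
\end{equation}
\end{definition}

Product charts exist by self-transversality. A product chart at $m$ induces one at
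each nearby point $p$: keep those $x_q$ that vanish at $p$, and count the others
among the coordinates $y$. Equivalent charts induce equivalent charts. Hence the
equivalence classes are the stalks of a sheaf of sets $\mathcal P$ on $M$. Lemma
\ref{section} in the appendix shows that $\mathcal P$ has a global section.

\begin{proposition}\label{immersion}
For all small $\varepsilon>0$ there is a closed Dirac structure
$\D_{f,\varepsilon}$ on $M$, depending smoothly on $\varepsilon$, with the
following properties.
\begin{enumerate}
\item Any given neighborhood of $f(N)$ contains the support of
$\D_{f,\varepsilon}$ when $\varepsilon$ is small enough.
\item Every leaf is a point or a product of two-spheres. There is a smooth map
$h:M\to M$, homotopic to the identity, which is constant on every leaf.
\item $\kappa(\D_{f,\varepsilon})=\phi_f^*\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
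Fix a global section of $\mathcal P$. Each $m\in M$ has a neighborhood $U_m$, a
product of coordinate balls, on which the section is induced by one product chart.
By \eqref{transition}, the differentials $\dr x_q$ define a metric on $\nu$ which
does not depend on the chart.

Choose a smooth function $\lambda:[0,\infty)\to[0,1]$, equal to $0$ on $[0,1]$ and
to $1$ on $[2,\infty)$, and put $\lambda_t=1-t+t\lambda$. In the chart $U_m$
consider the following three objects:
\begin{itemize}
\item the product of the sphere models $\mathsf S_\varepsilon$ in the variables
$x_q$ with the zero Poisson structure in the variables $y$;
\item the maps
$h_t\bigl((x_q),y\bigr)=\bigl((\lambda_t(|x_q|/\varepsilon)\,x_q),y\bigr)$,
$0\leq t\leq1$;
\item the map $e$ which sends a normal vector $u$ with $|u|\leq1$, at a point $p$
of the branch $q$, to the point with $x_q=\varepsilon u$ whose other coordinates
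are those of $p$.
\end{itemize}
Let $p\in U_m$. We claim that, on a neighborhood of $p$ and for all small
$\varepsilon$, these objects agree with those defined by the chart $U_p$. If
$x_q(p)\neq0$, then $|x_q|>2\varepsilon$ near $p$ for small $\varepsilon$. In this
factor the Dirac structure is then the zero Poisson structure and $h_t$ is the
identity, so $x_q$ may be counted among the coordinates $y$. What remains is a
change of coordinates \eqref{transition}. It preserves all three objects, because
they are defined in an $\SO(3)$-invariant way in each variable $x_q$, with $y$
fixed. This proves the claim.

Cover $M$ by finitely many open sets $U_i'$ whose closures lie in charts
$U_{m_i}$. The intersections of these closures are compact. So, for small
$\varepsilon$, the claim shows that the local objects agree on all
$U_i'\cap U_j'$. We obtain a Dirac structure $\D_{f,\varepsilon}$, a homotopy
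$h_t$ starting at the identity, and a tube $e$.

The structure $\D_{f,\varepsilon}$ is closed, since locally it is a product of
closed Dirac structures, and property 1 is clear. For small $\varepsilon$ every
leaf lies in one of the sets $U_i'$, where it is a product of points and of
spheres of radius less than $\varepsilon$ in the variables $x_q$. The map $h=h_1$
collapses such a set to a point. This gives property 2.

For $m\in U_i'$, the points $u\in e^{-1}(m)$ correspond to the indices $q$ with
$|x_q(m)|\leq\varepsilon$. Let $j_u$ be $\varepsilon^{-1}$ times the derivative of
$e$ at $u$ along the fiber of $\nu$. Its image $V_u$ is spanned by the three
coordinate vector fields of $x_q$. For the Euclidean metric of each chart $U_i'$
containing $m$, the maps $j_u$ are isometric and the spaces $V_u$ are mutually
orthogonal. Both properties persist when these metrics are patched by a partition
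of unity subordinate to the $U_i'$. For the patched metric, \eqref{subspace}
applied to $\bigoplus_uV_u$ shows that $\D_{f,\varepsilon}=\D_A$, where $A$ is the
automorphism in \eqref{directsum} with $V=TM$. This proves property 3.
\end{proof}

\section{The stable realization theorem}\label{sec:stable}

We now find the stable maps that are needed. The argument passes to the normalizer
of a maximal torus, as in the proof by \cite{Be74} of the splitting theorem of
\cite{Se73}; see \cite{Mi85} for the related stable splittings of the classical
groups. The normalizer also enters the work of \cite{QT26} on open manifolds.

\begin{theorem}\label{stable}
For every $\xi\in\KO(M)$ there is an admissible immersion $f$ such that
$\kappa(\D_{f,\varepsilon})=2\xi$.
\end{theorem}

\begin{proof}
By (S2) and Proposition \ref{immersion}, it suffices to find a stable map
$\phi:M_+\to\MSO(3)$ with $\phi^*\sigma=2\xi$. Represent $\xi$ by a map
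$b:M\to\OO(2l+1)$ with $l\geq1$. Multiplying $b$ by a constant reflection does not
change $2\xi$, so we may assume that $b$ takes values in $K=\SO(2l+1)$. Let
$\iota\in\KO(K)$ be the class of the inclusion $K\to\OO$. Then $\xi=b^*\iota$.

Let $T\subseteq K$ be the standard maximal torus and $N(T)$ its normalizer, acting
on $T$ by conjugation. Consider
\[
Y=K\times_{N(T)}T,\qquad c:Y\to K,\qquad c[k,s]=ksk^{-1}.
\]
A point of $Y$ is an unordered family of $l$ mutually orthogonal planes in
$\R^{2l+1}$, together with an element $g\in K$ which acts as a rotation on each of
them. The map $c$ forgets the planes. The manifold $Y$ is compact and connected,
and $\dim Y=\dim K$. Its tangent bundle is associated to the representation
$\mathfrak k/\mathfrak t\oplus\mathfrak t\cong\mathfrak k$ of $N(T)$. Since this
representation extends to $K$, the manifold $Y$ is parallelizable. If the $l$
rotation angles of $g\in K$ are distinct and lie in $(0,\pi)$, then $g$ has
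exactly one preimage under $c$. These elements form a nonempty open set, so $c$ has
degree $\pm1$. Lemma \ref{degreeone} gives a stable map $\tau:K_+\to Y_+$ with
\begin{equation}\label{eq1}
\tau^*c^*\iota=\iota.
\end{equation}

Let $\tilde Y\to Y$ be the $l$-fold covering obtained by marking one of the
planes. The marked planes form a bundle $W\to\tilde Y$ with the automorphism
$g|_W$. The element $g$ fixes the line orthogonal to the $l$ planes. So (S1) gives
a stable map $t:Y_+\to\tilde Y_+$ with
\begin{equation}\label{eq2}
t^*[W,g|_W]=c^*\iota.
\end{equation}

The bundle $V=W\oplus\Lambda^2W$ has rank three and is oriented by the frames
$(w_1,w_2,w_1\wedge w_2)$, where $(w_1,w_2)$ is any orthonormal basis of $W$. In
such a basis, $g|_W$ is the rotation by an angle $\theta\in[-\pi,\pi]$. Put
\[
x=\frac{\theta}{\pi}\,w_1\wedge w_2\in D(V).
\]
Reversing the orientation of the basis changes the signs of both factors. Hence $x$
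is well defined unless $\theta=\pm\pi$, and in that case $|x|=1$. After embedding
$V$ in a trivial bundle, we therefore get a continuous map
$\psi:\tilde Y\to\MSO(3)$.

Replacing $\vartheta$ by the function $r\mapsto2\pi r$ on $[0,1]$ changes $\sigma$
by a pointed homotopy, as one sees by linear interpolation. After this replacement,
$a(x)$ is the rotation of $W$ by the angle $2\theta$. Thus
\begin{equation}\label{eq3}
\psi^*\sigma=[W,(g|_W)^2]=2\,[W,g|_W].
\end{equation}
By \eqref{eq1}, \eqref{eq2} and \eqref{eq3}, the stable map
$\phi=\psi\circ t\circ\tau\circ b$ satisfies $\phi^*\sigma=2b^*\iota=2\xi$.
\end{proof}

\begin{remark}\label{sharp}
The construction yields no other classes. Identify $\R\oplus\R^3$ with the
quaternions and put $g(x)=-\exp\bigl(\tfrac12\vartheta(|x|)\,x/|x|\bigr)$, so that
$g=1$ on the unit sphere. Then $1\oplus a(x)$ is the product of left multiplication
by $g(x)$ and right multiplication by $\overline{g(x)}$. These two automorphisms are
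conjugate under quaternionic conjugation, which commutes with $\SO(3)$. Hence
$\sigma$ is divisible by two on every finite subcomplex of $\MSO(3)$. Its half acts
on $\R^4$ and does not fit into a normal disc.
\end{remark}

\section{The kernel of stabilization}\label{sec:unstable}

In this section $n\geq3$. We first describe two more local models and then show
that they generate the kernel of $\kappa$. In each case the flat metric of the
model is extended to a metric on $M$.

\subsection{The ball model and the circle model}

Suppose that $n=2l$ is even, and let $B\subseteq M$ be a coordinate ball,
identified with the unit ball of $\C^l$. Let $C_B(z)$ be multiplication by
$e^{i\vartheta(|z|)}$ on the line $\C z$ and the identity on its orthogonal
complement. Extend $C_B$ by the identity to $M$. The complex lines through the
origin foliate $\C^l\setminus\{0\}$. So, by Lemma \ref{ranktwo}, every power of
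$C_B$ defines a closed Dirac structure.

Now let $n$ be arbitrary and let $\gamma\subseteq M$ be an oriented embedded
circle. Identify a tubular neighborhood of $\gamma$ with the quotient of
$\R\times D^{n-1}$ by $(s,z)\sim(s+1,\rho z)$, where $\rho\in\OO(n-1)$. Choose a
smooth nonincreasing function $\varphi:[0,1]\to[0,\pi]$ with $\varphi(r)=\pi-r$
near $0$ and $\varphi=0$ near $1$. Then
\[
v=\cos\varphi(|z|)\,\partial_s+\sin\varphi(|z|)\,\frac{z}{|z|}
\]
is a smooth unit vector field on the tubular neighborhood, and
\[
C_\gamma=r_{\partial_s}\,r_v
\]
extends by the identity to $M$. For $z\neq0$, this automorphism is the identity on
the orthogonal complement of the involutive plane field spanned by $\partial_s$ and
the radial vector field. By Lemma \ref{ranktwo} the Courant tensor vanishes for
$z\neq0$, and by continuity it vanishes everywhere. So $C_\gamma$ defines a closed
Dirac structure.

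In both models the leaves have dimension at most two.

\subsection{Generators of the kernel}

\begin{proposition}\label{kernel}
Let $f:N\to M$ be admissible. Every element of $\ker\kappa$ is represented by a
closed Dirac structure whose support is disjoint from $f(N)$ and whose leaves have
dimension at most two.
\end{proposition}

\begin{proof}
Put $\LL_j=\pi_0\Gamma(\OO(TM\oplus\R^j))$. For $j\geq1$, let $\mathcal S_j$ be the
space of sections of the sphere bundle $S(TM\oplus\R^j)$, with the last basis vector
$e_j$ as base point. Evaluation on $e_j$ gives exact sequences
\[
\pi_1\mathcal S_j\xrightarrow{\ \partial_j\ }\LL_{j-1}\longrightarrow\LL_j
\longrightarrow\pi_0\mathcal S_j .
\]
Let $\zeta\in\ker\kappa\subseteq\LL_0$. By Lemma \ref{stablerange}, its image in
$\LL_2$ is trivial. Fix two disjoint closed coordinate balls $B$ and $B'$ in the
complement of $f(N)$. Recall that the complement of a ball in $M$ has the homotopy
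type of a complex of dimension at most $n-1$.

\medskip
\emph{Step 1: the image of $\partial_2$.}
The fiber of $S(TM\oplus\R^2)$ is $S^{n+1}$. By obstruction theory, every loop in
$\mathcal S_2$ is homotopic to one that is constant outside $B$. Hence the image of
$\partial_2$ is generated by an element $\delta\in\LL_1$ which is the identity
outside $B$ and is given on $B/\partial B=S^n$ by the clutching map
$S^n\to\SO(n+1)$ of the bundle $\SO(n+2)\to S^{n+1}$. So the image of $\zeta$ in
$\LL_1$ is $\delta^k$ for some $k\in\Z$.

Suppose that $n$ is odd. The clutching map followed by evaluation on $e_1$ has
degree $\pm\chi(S^{n+1})=\pm2$. The normal bundle of the section $-e_1$ in
$S(TM\oplus\R)$ is $TM$. So any other section has an integer intersection number
with $-e_1$, whether or not $M$ is orientable. This number is $\pm2k$ for the
evaluation of $\delta^k$, and it is $0$ for $e_1$. Since $\delta^k$ comes from
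$\LL_0$, we get $k=0$.

Suppose that $n=2l$. We claim that $C_B$ represents $\delta^{\pm1}$. This is the
classical description of the clutching map of $\UU(l+1)\to S^{2l+1}$ (\cite{St51},
\S24), which can be seen as follows. For $z$ in the unit ball of $\C^l$ and
$\theta\in[0,2\pi]$, let $R(z,\theta)\in\UU(l+1)$ be multiplication by $e^{i\theta}$
on the line spanned by $w=(z,\sqrt{1-|z|^2})$, and the identity on the orthogonal
complement. For the last basis vector $b$ of $\C^{l+1}$ we have
\[
R(z,\theta)\,b=b+(e^{i\theta}-1)\sqrt{1-|z|^2}\;w .
\]
This maps the interior of $D^{2l}\times[0,2\pi]$ bijectively onto
$S^{2l+1}\setminus\{b\}$ and the boundary to $b$. Hence the restriction of $R$ to
the boundary is the clutching map, up to sign. It equals the identity for
$\theta\in\{0,2\pi\}$, and on $S^{2l-1}\times[0,2\pi]$ it is $C_B$ written in polar
coordinates. This proves the claim.

In both cases we can write $\zeta=\zeta_1\zeta_2$, where $\zeta_1$ is trivial or a
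power of the class of $C_B$, and $\zeta_2$ lies in the image of $\partial_1$.

\medskip
\emph{Step 2: the image of $\partial_1$.}
A generic loop in $\mathcal S_1$ meets the section $-e_1$ along a compact
one-dimensional submanifold of $M\times(0,1)$. The normal bundle of this submanifold
is identified with $TM$, which orients the submanifold. Its homology class is
Poincar\'e dual to the primary obstruction to contracting the loop. If this
obstruction vanishes, the loop is homotopic to one that is constant outside $B'$. So
there is an exact sequence
\begin{equation}\label{pi1}
\Z/2=\pi_{n+1}(S^n)\longrightarrow\pi_1\mathcal S_1\longrightarrow H_1(M;\Z).
\end{equation}

For a circle $\gamma$ as above and $0\leq t\leq\pi/2$, put
\[
u_t=\cos t\,e_1+\sin t\,\partial_s,\qquad
v_t=\cos t\,e_1+\sin t\,v,\qquad C_t=r_{u_t}r_{v_t}.
\]
Then $C_t$ is the identity near the boundary of the tubular neighborhood, $C_0=1$,
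and $C_{\pi/2}=C_\gamma\oplus1$. Thus $\ell_\gamma(t)=C_te_1$ is a loop in
$\mathcal S_1$, and $\partial_1\ell_\gamma$ is the class of $C_\gamma$. We have
\[
r_{v_t}e_1=-\cos2t\,e_1-\sin2t\,v,\qquad
r_{u_t}e_1=-\cos2t\,e_1-\sin2t\,\partial_s .
\]
Therefore $C_te_1=-e_1$ if and only if $t=\pi/4$ and $v=-\partial_s$, that is, if
and only if $t=\pi/4$ and $z=0$. Along this circle, the derivative of $\ell_\gamma$
in the normal directions is
\begin{equation}\label{framing}
(\dot z,\dot t)\longmapsto-\dot z-4\,\dot t\,\partial_s .
\end{equation}
So the intersection is transverse, and the image of $\ell_\gamma$ in $H_1(M;\Z)$ is
$\pm[\gamma]$, with a sign depending only on $n$.

Let $\gamma_0$ be a round circle in $B'\subseteq\R^n$, with its standard tubular
neighborhood. Regard it as a circle in $\R^n\times\R$. Up to constant matrices, the
framing \eqref{framing} differs from the framing that extends over a disc by the loop
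of frames formed by the radial and tangent vectors of $\gamma_0$. This loop is a full
rotation in a plane and generates $\pi_1\SO(n)$. By Pontryagin's description of
$\pi_{n+1}(S^n)$ in terms of framed circles, $\ell_{\gamma_0}$ is the image of the
generator of $\Z/2$ in \eqref{pi1}.

Since $n\geq3$ and $f$ has codimension three, every class in $H_1(M;\Z)$ is
represented by an embedded circle $\gamma$ disjoint from $f(N)\cup B\cup B'$. We take
its tubular neighborhood disjoint from this set as well. By \eqref{pi1}, every element
of $\pi_1\mathcal S_1$ equals $\ell_\gamma$ or $\ell_\gamma\ell_{\gamma_0}$ for such a
circle. Hence $\zeta_2$ is represented by $C_\gamma$ or by $C_\gamma C_{\gamma_0}$.

The models used for $\zeta_1$ and $\zeta_2$ have disjoint supports, all disjoint from
$f(N)$. Gluing them gives the required Dirac structure.
\end{proof}

\section{The existence theorem}\label{sec:main}

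\begin{theorem}[Existence of closed Dirac structures]\label{main}
Let $M$ be a compact connected manifold and $\D$ a Dirac structure on $M$ with
$\kappa(\D)\in2\KO(M)$. Then $\D$ is homotopic to a closed Dirac structure. More
generally, for every closed three-form $H$ on $M$, it is homotopic to an $H$-closed
Dirac structure.
\end{theorem}

\begin{proof}
If $n\leq2$, then $\Lambda^3\D^*=0$ and $\D$ itself is $H$-closed. Let $n\geq3$. By
Theorem \ref{stable} there is an admissible immersion $f$ with
$\kappa(\D_{f,\varepsilon})=\kappa(\D)$. The element
\[
\zeta=[\D_{f,\varepsilon}]^{-1}[\D]\in\LL(M)
\]
does not depend on $\varepsilon$ and lies in $\ker\kappa$. Represent it by a closed
Dirac structure $\D''$ as in Proposition \ref{kernel}. For small $\varepsilon$, the
supports of $\D_{f,\varepsilon}$ and $\D''$ are disjoint. Gluing them gives a closed
Dirac structure $\D'$ homotopic to $\D$.

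Let $h$ be the map of Proposition \ref{immersion}. The form $h^*H$ vanishes on the
leaves of $\D_{f,\varepsilon}$, because $h$ is constant on them. It vanishes on the
leaves of $\D''$, because they have dimension at most two. So $\D'$ is also
$h^*H$-closed. Since $h$ is homotopic to the identity, $h^*H-H=\dr B$ for a two-form
$B$. By \eqref{gauge}, $e^B\D'$ is $H$-closed, and it is homotopic to $\D$.
\end{proof}

The following corollaries hold for $H$-closed structures as well.

\begin{corollary}\label{finiteindex}
The group $\LL(M)$ has a normal subgroup with quotient $(\Z/2)^r$, for some finite
$r$, all of whose elements are represented by closed Dirac structures. In particular,
$\D_{A^2}$ is homotopic to a closed Dirac structure for every orthogonal automorphism
$A$ of $TM$. If the Dirac structures on $M$ fall into infinitely many homotopy
classes, then so do the closed ones.
\end{corollary}

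\begin{proof}
Take the kernel of $\LL(M)\to\KO(M)/2\KO(M)$. The target is a finite dimensional
vector space over $\Z/2$.
\end{proof}

\begin{corollary}\label{bott}
Every element of $\bigoplus_kH^{4k-1}(M;\Q)$ has a positive integer multiple equal to
$\ph(\D)$ for a closed Dirac structure $\D$. One can choose $\D$ so that each of its
leaves is a point or a product of two-spheres.
\end{corollary}

\begin{proof}
The Pontryagin character is a rational isomorphism. Apply Theorem \ref{stable} and
Proposition \ref{immersion}.
\end{proof}

On some manifolds the divisibility condition is automatic, and we get the full
existence $h$-principle.

\begin{corollary}\label{full}
Assume that $H^j(M;\Z/2)=0$ for all $j>0$ with $j\equiv0,1,3,7\pmod8$. Then every
Dirac structure of even type on $M$ is homotopic to a closed one. If in addition
$\chi(M)\neq0$, then this holds for every Dirac structure on $M$.
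\end{corollary}

\begin{proof}
The class of a structure of even type lies in the subgroup $[M,\SO]$ of $\KO(M)$. This
subgroup has a finite filtration whose quotients are subquotients of the groups
$H^j(M;\pi_j\SO)$, $j>0$. By Bott periodicity, $\pi_j\SO$ is $\Z/2$ for $j\equiv0,1$,
it is $\Z$ for $j\equiv3,7$, and it vanishes otherwise. Since $H^j(M;\Z)/2$ injects
into $H^j(M;\Z/2)$, all these cohomology groups are finite of odd order. So every
element of $[M,\SO]$ is divisible by two, and Theorem \ref{main} applies.

The manifold $M$ is orientable because $H^1(M;\Z/2)=0$. An automorphism of $TM$ with
determinant $-1$ changes the sign of the Euler class. So, if $\chi(M)\neq0$, every
Dirac structure is of even type.
\end{proof}

\begin{remark}
The condition in Theorem \ref{main} is not necessary. On an odd dimensional manifold,
$TM\oplus\{0\}$ is closed and of odd type, so its class is not divisible by two. We do
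not know whether every Dirac structure on a compact manifold is homotopic to a closed
one. By Remark \ref{sharp}, this cannot be shown with the models used here.
\end{remark}

\section{Symmetries and optimal reduction}\label{sec:reduction}

In this section a connected Lie group $G$ acts freely and properly on a connected
manifold $M$, with compact quotient $\pi:M\to\bar M$. Let $\mathcal V$ be the vertical
bundle and $\mathcal K^\perp=TM\oplus\mathcal V^\circ$.

We recall the free case of the reduction procedure of \cite{JR10}. Let $\D$ be a closed
invariant Dirac structure such that $\D\cap\mathcal K^\perp$ has constant rank. Then the
distribution $\mathcal D_G=\pi_{TM}(\D\cap\mathcal K^\perp)$ is integrable, and the
optimal momentum map $\mathcal J$ is the projection onto its leaf space. If the
stabilizer $G_\rho$ of a leaf $\mathcal J^{-1}(\rho)$ acts properly on that leaf, then
$M_\rho=\mathcal J^{-1}(\rho)/G_\rho$ is a presymplectic manifold. We show that, for a
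subgroup of finite index of the invariant homotopy classes, all these hypotheses can be
achieved by a deformation.

An invariant metric identifies the invariant Dirac structures with the orthogonal
automorphisms $A$ of the vector bundle $TM/G\to\bar M$. Put
$\kappa_G(\D_A)=[TM/G,A]\in\KO(\bar M)$.

\begin{theorem}\label{symmetric}
Assume that $\dim G\geq2$, and let $\D$ be an invariant Dirac structure, not necessarily
closed, with $\kappa_G(\D)\in2\KO(\bar M)$. Then $\D$ is homotopic, through invariant
Dirac structures, to a closed one $\D'$ for which $\D'\cap\mathcal K^\perp$ has constant
rank and all the groups $G_\rho$ are trivial. The optimal reduced spaces of $\D'$ are
points and products of two-spheres.
\end{theorem}

\begin{proof}
Theorem \ref{stable} and Proposition \ref{immersion} give a closed Dirac structure
$\bar\D$ on $\bar M$ with $\kappa(\bar\D)=\kappa_G(\D)$, and a map $h:\bar M\to\bar M$
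which is homotopic to the identity and constant on the leaves of $\bar\D$. The principal
bundle $M\to\bar M$ is isomorphic to its pullback by $h$, and we identify the two. Pull
back by $h$ a connection and a system of local trivializations. Write
$\operatorname{hor}$ for the horizontal lift and define
\[
\D'=\{(\operatorname{hor}v,\alpha)\mid(v,\operatorname{hor}^*\alpha)\in\bar\D\}.
\]
This is an invariant Dirac structure. Each leaf $L$ of $\bar\D$ lies in the domain of one
of the pulled back trivializations, and the submanifolds $L\times\{g\}$ are horizontal
because $h$ is constant on $L$. So, in each of these trivializations, $\D'$ is the product
of $\bar\D$ with the zero Poisson structure on $G$. Hence $\D'$ is closed.

By \eqref{subspace}, for a metric adapted to the connection, the automorphism of $\D'$ is
that of $\bar\D$ on the horizontal bundle and the identity on $\mathcal V$. Therefore
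$\kappa_G(\D')=\kappa(\bar\D)=\kappa_G(\D)$. The rank of $TM/G$ is at least
$\dim\bar M+2$, so Lemma \ref{stablerange} gives an invariant homotopy from $\D$ to $\D'$.

Finally,
$\D'\cap\mathcal K^\perp=\{(\operatorname{hor}v,\pi^*\bar\alpha)\mid(v,\bar\alpha)\in\bar\D\}$
has constant rank $\dim\bar M$. The leaves of $\mathcal D_G$ are the sets $L\times\{g\}$.
Their stabilizers are trivial, and the corresponding reduced space is $L$.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}
Let $M=S^n$. By Corollary \ref{full}, every Dirac structure on $S^n$ is homotopic to a
closed one if $n\equiv2,4,6\pmod8$. The same is true on every $\Z/2$-homology sphere of
such a dimension. If $n\equiv5\pmod8$, it is true for structures of even type. If
$n\equiv3\pmod4$, Corollary \ref{bott} gives infinitely many homotopy classes of closed
Dirac structures. In particular, the space of closed Dirac structures on $S^n$ then has
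infinitely many path components.

For $n=3$ and $n=7$, the homotopy classes of even type form the group
$\pi_n\SO(n)\cong\Z$, whose image in $\pi_n\SO\cong\Z$ is $2\Z$. By Theorem \ref{main},
all of them contain closed Dirac structures.
\end{example}

\begin{example}
The characteristic classes of $\D_{f,\varepsilon}$ can be read off from the immersion. The
rational cohomology of $\MSO(3)$ is $U\cdot\Q[p_1]$ in positive degrees, where $U$ is the
Thom class. Pull back to a bundle $W\oplus\R$, where $W$ is the universal oriented plane
bundle with Euler class $w$, and restrict to the axis $\R$. If $\theta$ is the generator of
the compactly supported cohomology of the axis, then $U$ restricts to $\theta w$ and $p_1$
to $w^2$, so the restriction is injective. Along the axis, $a$ rotates $W$ through two full
turns. Hence $\ph(\sigma)$ restricts to $\pm2\theta(e^w-e^{-w})$, and
\[
\ph(\D_{f,\varepsilon})=\pm\,4\,f_!\Bigl(\sum_{j\geq0}\frac{p_1(\nu)^j}{(2j+1)!}\Bigr),
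\]
where $f_!$ is the Gysin map.

Take for $N$ the projective plane $\C P^2$, embedded as an adjoint orbit in the unit sphere
$S^7\subseteq\mathfrak{su}(3)$. Then $\langle p_1(\nu),[N]\rangle=-3$, so
$\langle\ph(\D_{f,\varepsilon}),[S^7]\rangle=\pm2$. A generator of $\pi_7\SO$ has Pontryagin
character $\pm1$. Thus the construction of Section \ref{sec:embedded}, applied to
$\C P^2\subseteq S^7$, gives a closed Dirac structure with leaves of dimension at most two
whose class generates $\pi_7\SO(7)$.
\end{example}

\appendix
\section{Compatible product charts along an immersion}

The following lemma is a version of the familiar fact that tubular neighborhoods of the
sheets of a self-transverse immersion can be chosen compatibly (compare \cite{KS78}). We
prove it in the form used in Section \ref{sec:immersion}.

\begin{lemma}\label{section}
For an admissible immersion $f:N\to M$, the sheaf $\mathcal P$ of equivalence classes of
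product charts has a global section.
\end{lemma}

\begin{proof}
Let $M_k$ be the closed set of points with at least $k$ preimages under $f$. We construct a
section on a neighborhood of $M_k$ by descending induction on $k$. For large $k$ the set
$M_k$ is empty, and $M_0=M$. So let $s$ be a section on an open set
$\mathcal O\supseteq M_{k+1}$.

The set $S=M_k\setminus M_{k+1}$ is a submanifold of $M$. Its normal bundle $E$ has fibers
$E_m=\bigoplus_{q\in f^{-1}(m)}\nu_q$. Locally on $S$, let $E^q$ be the kernel of the
projection $E\to\nu_q$. For an open subset $S'\subseteq S$, consider germs along $S'$ of
local diffeomorphisms $\Phi:E|_{S'}\to M$. Call such a germ \emph{adapted} if it is the
identity on $S'$, induces the identity on the normal bundle, and maps each $E^q$ into the
branch $q$.

An adapted germ, together with inner products on the spaces $\nu_q$, defines a section of
$\mathcal P$ over $S'$: use local coordinates $y$ on $S'$ and oriented orthonormal frames of
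the $\nu_q$. Conversely, $s$ is given over $S\cap\mathcal O$ by such data. Indeed, in a
product chart representing $s$, take the standard inner products and let $\Phi$ send the
vector $(v_q)$ at the point $y$ of $S$ to the point with coordinates $((v_q),y)$. By
\eqref{transition}, these data do not depend on the chart.

There is an adapted germ $\Phi_0$ along all of $S$. To see this, patch the flat connections
of product charts by a partition of unity. Every branch is totally geodesic for the resulting
connection. Any splitting $E\to TM|_S$ maps $E^q$ into the tangent bundle of the branch $q$.
So the exponential map composed with a splitting is adapted.

Over $S\cap\mathcal O$, put $\Psi=\Phi_0^{-1}\circ\Phi$. This germ fixes the zero section of
$E$, induces the identity on its normal bundle, and preserves each $E^q$. Hence the germs
$\Psi_t(v)=t^{-1}\Psi(tv)$, $0<t\leq1$, have the same properties and extend smoothly to $t=0$
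by the identity. Choose a smooth function $\chi:M\to[0,1]$ with support in $\mathcal O$ and
equal to $1$ on an open set $\mathcal O'\supseteq M_{k+1}$. For $v\in E_m$ define
\[
\Phi_1(v)=\Phi_0\bigl(\Psi_{\chi(m)}(v)\bigr),
\]
which is understood as $\Phi_0(v)$ when $m\notin\mathcal O$. The map $\Phi_1$ is the identity
on $S$ and on its normal bundle, so it is a germ of a local diffeomorphism. It is adapted and
equals $\Phi$ over $S\cap\mathcal O'$. Using $\chi$ again, extend the inner products from
$S\cap\mathcal O'$ to $S$.

We obtain a section of $\mathcal P$ over $S$ which agrees with $s$ over $S\cap\mathcal O'$.
The sets $S$ and $M_k\cap\mathcal O'$ are open in $M_k$ and cover it, so the two sections
define a section over $M_k$. A section of a sheaf over a closed subset of a paracompact space
extends to a neighborhood of that subset. This completes the induction.
\end{proof}

\end{document}
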